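\documentclass[11pt]{amsart}
\usepackage[text={6.1in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\halt}{\mathrm{halt}}
\newcommand{\epsi}{\varepsilon}

\begin{document}
\title{Homotopy groups of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Given finite complexes $X$ and $Y$, count the classes in $[X,Y]$ which contain
  an $L$-Lipschitz map.  For simply connected $Y$ the count is polynomially
  bounded, and Manin showed that its degree need not be an integer.  We show that
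  in general every computable nondecreasing function which obeys the trivial
  upper bound occurs, up to constants.  It even occurs for a homotopy group of a
  complex with free abelian fundamental group.  In particular, finite complexes
  can have homotopy groups of intermediate growth.  The same mechanism shows that
  the homeomorphism problem is undecidable for closed manifolds with fundamental
  group $\Z$.  In the other direction, we extend Gromov's polynomial growth
  theorem from groups to spaces: $[X,Y]$ has polynomial growth for every $X$ if
  and only if a finite cover of $Y$ is nilpotent.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ and $Y$ be connected finite simplicial complexes with their standard
metrics.  We write $g_{[X,Y]}(L)$ for the number of homotopy classes of maps
$X \to Y$ which contain an $L$-Lipschitz map, and call this function the
\emph{growth} of $[X,Y]$.  Counting based classes of spheres gives the growth of
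$\pi_n(Y)$.  Two nondecreasing functions $g$ and $h$ are \emph{equivalent} if
there is a $C$ such that $g(L) \leq Ch(CL)$ and $h(L) \leq Cg(CL)$ for all
$L \geq 1$.  Up to equivalence, growth depends only on the homotopy types of $X$
and $Y$.  Simplicial approximation gives the trivial bound
$$\log g_{[X,Y]}(L)=O(L^{\dim X}),$$
which is attained by $\pi_n(T^n \vee S^n)$; see \cite{PCDF}.

Which functions arise in this way?  The question has mostly been studied in two
settings.  The first is that of simply connected targets, where growth is
polynomially bounded by work of Gromov \cite{GrHED} and of Manin and Weinberger
\cite{IRMC}.  Gromov \cite[Ch.~7]{GrMS} predicted that it is always an integer
power of $L$.  Manin and Weinberger found the counterexample $L^8\log L$, and
Manin \cite{Zoo} then obtained $L^{r+o(1)}$ for every rational $r>4$.  The error
term is removed by a theorem of Berdnikov and Manin \cite{BM}.

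The second setting is $\pi_1(Y)$, where one recovers the word growth of finitely
presented groups.  Here polynomial growth is equivalent to virtual nilpotence
\cite{GrPG}.  Grigorchuk \cite{Gri} constructed groups of \emph{intermediate}
growth, faster than every polynomial and slower than every exponential, and
Bartholdi and Erschler \cite{BE} realized a wide range of prescribed functions.
However, those groups are not finitely presented, so they do not yield finite
complexes.

In this paper we answer the question for all computable functions.  The trivial
bound turns out to be the only restriction.
\begin{thmA} \label{A}
  Let $g$ be a computable nondecreasing function from the positive integers to
  themselves.  Then $g$ is equivalent to the growth of some $[X,Y]$ if and only
  if $\log g(L)=O(L^\kappa)$ for some $\kappa$.  In that case $g$ is equivalent to
  the growth of $[S^n,Y]=\pi_n(Y)$ for a closed manifold $Y$ with fundamental
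  group $\Z^d$, where $n$ and $d$ depend only on $\kappa$.
\end{thmA}
Thus a homotopy group of a finite complex can grow like $e^{\sqrt L}$, like
$L^{\log L}$, or like $\log\log L$.  We know of no earlier example of
intermediate growth in this setting.  Some hypothesis such as computability is
unavoidable, since there are only countably many finite complexes.

The proof makes a homotopy group carry out a computation, and this has
consequences beyond growth.  For simply connected targets, one can decide whether
two maps are homotopic \cite{Brown,FV}, and homotopic $L$-Lipschitz maps are
joined by homotopies of polynomial size \cite{PCDF}.  Likewise, a closed simply
connected manifold of dimension at least $5$ can be recognized among simply
connected manifolds \cite{NW}.  The classical undecidability theorems in
topology, starting with Markov's \cite{Markov}, rest on unsolvable problems about
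fundamental groups.  We show that the group $\Z$ is already enough.
\begin{thmA} \label{B}
  There is no algorithm for any of the following problems.
  \begin{enumerate}[(i)]
  \item For a certain $n$ and a certain finite complex $Y$ with $\pi_1(Y)=\Z^2$,
    decide whether a PL map $S^n \to Y$ is nullhomotopic.
  \item For certain finite complexes $X$ and $Y$ with $\pi_1(Y)=\Z$, decide
    whether two PL maps $X \to Y$ are homotopic.
  \item For a certain closed PL manifold $M$ with $\pi_1(M)=\Z$, decide whether a
    closed PL manifold with fundamental group $\Z$ is homeomorphic (or PL
    homeomorphic, or homotopy equivalent) to $M$.
  \end{enumerate}
  In (i) and (ii), no computable function of $L$ bounds the Lipschitz constant of
  the best homotopy between homotopic $L$-Lipschitz maps.
\end{thmA}

Finally, we determine exactly how far polynomial growth extends.  Recall that a
space is \emph{nilpotent} if its fundamental group is nilpotent and acts
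nilpotently on each higher homotopy group.
\begin{thmA} \label{C}
  For a connected finite complex $Y$, the following are equivalent:
  \begin{enumerate}[(i)]
  \item the growth of $[X,Y]$ is polynomially bounded for every finite complex
    $X$;
  \item the growth of $\pi_n(Y)$ is polynomially bounded for every $n \geq 1$;
  \item some finite cover of $Y$ is nilpotent.
  \end{enumerate}
\end{thmA}
This joins the two settings above.  The proof uses Gromov's theorem for groups.
Note that Theorem \ref{A} says nothing about $n=1$, or about which polynomially
bounded functions occur for simply connected targets.

\subsection*{Techniques}
As in \cite{Zoo}, the examples are built by attaching cells along Whitehead
products.  Picture the universal cover of $Y$ as a plane containing several
families of parallel lines, with a sphere that can slide freely along each line.
Two transverse lines always meet, so up to translation there are finitely many
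such pairs.  Finitely many cells in $Y$ can therefore impose a relation on all of
their Whitehead products.  Three lines, on the other hand, bound a triangle.  Its
size is an unbounded integer attached to a triple Whitehead product, and it
bounds the Lipschitz constant needed to represent that product.  A relation which
changes the slope of one side at a corner multiplies the size by a rational
number.  In this way the triangle becomes the register of a machine.

To compute growth we need to know the whole homotopy group, and this takes two
more ideas.  We replace spheres by mod $p$ Moore spaces in dimensions chosen so
that nothing but triple products survives.  We also give the machine a clock and
a register which it never alters, so that configurations which occur in no
legitimate computation contribute no new elements.

Some ingredients have a long history.  Storing a computation in a single integer
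goes back to Minsky \cite{Minsky} and Conway \cite{Conway}.  Kharlampovich
\cite{Kh} simulated such machines in solvable groups, and Anick \cite{Anick}
encoded undecidable problems in the loop space homology of finite complexes,
using all degrees at once.  The indeterminacy behind Theorem \ref{B}(ii) is the
one exploited in \cite{IRMC}.  Half of Theorem \ref{C} adapts an argument of
Milnor \cite{Milnor}; for nullhomotopies in nilpotent spaces, see Hansen
\cite{Hansen}.

\subsection*{Outline of the paper}
Section 2 collects the geometric and homotopy-theoretic tools.  Section 3 gives
an explicit example of intermediate growth and then proves Theorem \ref{A}.
Theorem \ref{B} is proved in Section 4 and Theorem \ref{C} in Section 5.  We have
not tried to minimize dimensions.

\section{Technical background}

\subsection{Lipschitz representatives}

We write $|v|$ for the supremum norm of a vector.  Lipschitz constants of maps to
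a finite CW complex are measured in a fixed homotopy equivalent simplicial
complex.  If two classes in $\pi_*(Y)$ have $O(L)$-Lipschitz representatives,
then so do their sum and their Whitehead product, since both are obtained by
precomposing with a fixed map.  Certain much longer sums are just as cheap.
\begin{lem} \label{lem:sum}
  Fix a based map $\R^k/\Z^k \to Y$, and let $\gamma_v \in \pi_1(Y)$ be the image
  of $v \in \Z^k$.  Fix an integer $p$ and a class $\beta \in \pi_j(Y)$, where
  $j \geq \max(k,2)$.  Then every sum $\sum_{|v| \leq L} c_v\gamma_v\beta$ with
  integer coefficients $0 \leq c_v<p$ has an $O(L)$-Lipschitz representative.
\end{lem}
\begin{proof}
  We may assume that the map from the torus is Lipschitz.  Let
  $\varphi:\R \to \R$ be a Lipschitz function which commutes with integer
  translations and vanishes on $[-\frac14,\frac14]$.  Map the cube
  $[-L-1,L+1]^j$ to $\R^k$ by
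  $\xi \mapsto (\varphi(\xi_1),\ldots,\varphi(\xi_k))$.  Extend this to an
  $O(1)$-Lipschitz map on the cube of twice the size which vanishes on its
  boundary.  The resulting map to $Y$ is nullhomotopic rel boundary, and it is
  constant on a small cube around each point $(v,0)$ with $|v| \leq L$.  On that
  small cube, replace it by a fixed representative of $c_v\beta$.  Now rescale
  the domain to unit size.
\end{proof}

\subsection{From complexes to manifolds} \label{S:thick}

Let $K$ be a finite $k$-complex, PL embedded in $\R^N$ with $N \geq 2k+5$.  Let
$M(K)$ be the boundary of a regular neighborhood.  By general position, the
projection $M(K) \to K$ is $(N-k-1)$-connected, and so it has a homotopy section.
For $N$ large, these two maps show that $\pi_n(M(K))$ and $\pi_n(K)$ have
equivalent growth.  It is therefore enough to prove Theorem \ref{A} for
complexes.

If two $k$-complexes $K$ and $K'$ are simple homotopy equivalent, then $M(K)$ and
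$M(K')$ are PL homeomorphic \cite{JHC,Wall}.  When the fundamental group is $\Z$,
every homotopy equivalence is simple.

\subsection{Spaces with torsion homology}

At a large prime, low-dimensional homotopy groups occur only in the degrees where
iterated Whitehead products could live.
\begin{lem} \label{lem:window}
  Let $p$ be an odd prime.  Let $Z$ be a CW complex with one vertex and no
  $1$-cells whose reduced integral homology is $p$-primary torsion.  If
  $\pi_i(Z) \neq 0$ and $i<p$, then $i-1$ is a sum of numbers of the form
  $\dim e-1$, where the $e$ are positive-dimensional cells of $Z$, possibly
  repeated.
\end{lem}
\begin{proof}
  We use the Goodwillie tower of the identity \cite{Good,Johnson}.  It converges
  on simply connected spaces, and its $k$th layer is $\Omega^\infty E_k$, where
  $$E_k=(\partial_k \wedge Z^{\wedge k})_{h\Sigma_k}$$
  and the spectrum $\partial_k$ is nonequivariantly a finite wedge of copies of
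  $S^{1-k}$.  Since $E_k$ is $k$-connected, we have $\pi_i(E_k) \neq 0$ for some
  $k<i$.

  The homology of $E_k$ is $p$-primary, and the stable stems $\pi^s_t$ have order
  prime to $p$ for $0<t<2p-3$.  The Atiyah--Hirzebruch spectral sequence
  therefore gives $H_i(E_k) \neq 0$.  As $k<p$, this group is a quotient of
  $H_i(\partial_k \wedge Z^{\wedge k})$.  Hence $Z^{\wedge k}$ has a cell of
  dimension $i+k-1$, which is the claim.
\end{proof}

\subsection{Wedges of Moore spaces} \label{S:moore}

Fix an integer $D \geq 21$, and set
$$a=D, \qquad b=D+5, \qquad c=D+15, \qquad n=a+b+c+1=3D+21.$$
These numbers are chosen so that for integers $i,j,l \geq 0$ and
$0 \leq e \leq i+j+l$,
\begin{equation} \label{degrees}
  ia+jb+lc+e \in \{n-2,n-1\} \quad\Longrightarrow\quad i=j=l=1 \text{ and } e=0.
\end{equation}
Indeed, the sum is at most $2D+32<n-2$ if $i+j+l \leq 2$, and at least $4D>n-1$
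if $i+j+l \geq 4$.  If $i+j+l=3$, we need $5j+15l+e \in \{19,20\}$, which forces
$j=l=1$ and $e=0$.

Fix a prime $p>n$ and write $P(j)=S^{j+1} \cup_p e^{j+2}$.  Let
$W=W_A \vee W_B \vee W_C$, where the three summands are arbitrary wedges of
copies of $P(a)$, $P(b)$ and $P(c)$, respectively.  Their bottom homotopy groups
$A$, $B$ and $C$ are $\F$-vector spaces with one basis vector for each copy.
\begin{lem} \label{lem:triple}
  \begin{enumerate}[(i)]
  \item The group $\pi_n(W)$ is the direct sum of two copies of
    $A \otimes B \otimes C$, included by sending $x \otimes q \otimes y$ to
    $[[x,q],y]$ and to $[[x,y],q]$.
  \item Let $R$ be a wedge of copies of $P(a+b)$, $P(b+c)$ and $P(a+c)$, and let
    $Z$ be the mapping cone of a map $f:R \to W$.  Then $\pi_n(W) \to \pi_n(Z)$
    is onto.  Its kernel is generated by the products $[f_*r,\xi]$ of degree $n$,
    where $r$ is the bottom class of one of the copies in $R$ and $\xi$ lies in
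    $A$, $B$ or $C$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The Hilton--Milnor theorem \cite[Ch.~XI]{GW} states that for connected
  complexes $X_\nu$,
  $$\pi_*(\Sigma X_1 \vee \cdots \vee \Sigma X_k) \cong
  \bigoplus_w \pi_*(\Sigma X^w).$$
  Here $w$ runs over a Hall basis of the free Lie algebra on $k$ letters, $X^w$
  is the smash product of the letters of $w$, and each summand is included by the
  corresponding generalized Whitehead product.

  Apply this to $W \vee R$, viewed as a wedge of six suspensions.  Give $W_A$,
  $W_B$, $W_C$ the multidegrees $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, and give the
  three parts of $R$ the multidegrees $(1,1,0)$, $(0,1,1)$, $(1,0,1)$.  If $w$
  has multidegree $(i,j,l)$, then the positive-dimensional cells of $\Sigma X^w$
  have dimensions $1+ia+jb+l  c+e$ with $0 \leq e \leq i+j+l$.  By Lemma
  \ref{lem:window} and \eqref{degrees}, no word contributes to $\pi_{n-1}$, and
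  only words of multidegree $(1,1,1)$ contribute to $\pi_n$.

  For such a word, $\Sigma X^w$ is $(n-1)$-connected.  Its group $\pi_n$ is the
  tensor product of the bottom groups of the letters, and by naturality it is
  included via ordinary Whitehead products.  There are five such words.  Two
  involve only $W$, and these give (i).  The other three pair a part of $R$ with
  the complementary part of $W$.

  For (ii), consider the map of pairs
  $(W \vee \operatorname{Cone}R,W \vee R) \to (Z,W)$.  The first pair and the
  retraction $\mathrm{id} \vee f:W \vee R \to W$ are both $(a+b+1)$-connected.
  By homotopy excision \cite[Thm.~4.23]{Hatcher}, the map of pairs is an
  isomorphism on $\pi_i$ for $i<2(a+b+1)$, and in particular for $i \leq n+1$.
  Write $K_i$ for the kernel of the map $\pi_i(W \vee R) \to \pi_i(W)$ which
  collapses $R$.  We obtain an exact sequence
  $$K_n \xrightarrow{(\mathrm{id} \vee f)_*} \pi_n(W) \to \pi_n(Z)
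  \to K_{n-1}=0,$$
  and $K_n$ is the sum of the last three summands above.
\end{proof}

\section{The zoo}

\subsection{Affine presentations}

Let $\Lambda=\Z^h$.  An \emph{affine presentation in $h$ variables} has
generators $e_\sigma(v)$, where $v \in \Lambda$ and $\sigma$ runs over a finite set
of symbols.  Its relations come from finitely many \emph{rules}, each of the form
$$e_\sigma(Ev+v_0)=e_{\sigma'}(E'v+v_0') \quad\text{for all }v \in \Lambda,
\qquad\text{or}\qquad e_\sigma(Ev+v_0)=0 \quad\text{for all }v \in \Lambda.$$
Here $E$ and $E'$ are integer matrices, possibly singular, and
$v_0,v_0' \in \Lambda$.  We write $V$ for the module so presented, and $V_L$ for
the span of the $e_\sigma(v)$ with $|v| \leq L$.  The coefficients are $\F$ in
this section and $\Z$ in most of the next.

We first rewrite such a presentation in terms of two commuting actions.  Let
$\Gamma=\Lambda \times \Lambda$, with factors $\Lambda_1$ and $\Lambda_2$.  Let
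$S$ be the $\Gamma$-set consisting of the following disjoint copies of $\Lambda$:
\begin{itemize}
\item for each symbol $\sigma$, a copy $S_\sigma$ with origin $q_\sigma$, on which
  $(u,u')$ acts by adding $u+u'$;
\item for each side $e_\sigma(Ev+v_0)$ of each rule, an auxiliary copy on which
  $(u,u')$ acts by adding $u+Eu'$.
\end{itemize}
Let $B$ be the module with basis $S$.  Define two finite subsets of $B$ as
follows.  For each auxiliary copy, $\Rel_1$ contains the difference between its
origin and the corresponding $q_\sigma$.  For each rule, $\Rel_2$ contains the
point $v_0$ in the copy of its left side, minus the point $v_0'$ in the copy of
its right side if there is one.

The $\Lambda_1$-translates of $\Rel_1$ identify each auxiliary copy with its
$S_\sigma$.  After this identification, the $\Lambda_2$-translates of $\Rel_2$ are
exactly the given relations.  Therefore
\begin{equation} \label{two}
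  V=B/\operatorname{span}(\Lambda_1\Rel_1 \cup \Lambda_2\Rel_2),
\end{equation}
and the point $v$ of any copy represents a generator $e_\sigma(v)$.

\begin{thm} \label{thm:real}
  Take $D \geq \max(21,h)$, and let $n$ and $p$ be as in \S\ref{S:moore}.  Let
  $V$ be an $\F$-vector space with an affine presentation in $h$ variables.  Then
  there is a finite complex $Y$ with $\pi_1(Y)=\Z^{2h}$ and an isomorphism
  $\pi_n(Y) \cong V$ such that:
  \begin{enumerate}[(i)]
  \item $\pi_1(Y)$ acts trivially on $\pi_n(Y)$;
  \item every element of $V_L$ has an $O(L)$-Lipschitz representative;
  \item every $L$-Lipschitz map $S^n \to Y$ represents an element of $V_{O(L)}$.
  \end{enumerate}
  In particular, the growth of $[S^n,Y]=\pi_n(Y)$ is equivalent to
  $p^{\dim V_L}$.
\end{thm}
\begin{proof}
  Let $A=\F[\Gamma/\Lambda_1]$ and $C=\F[\Gamma/\Lambda_2]$, and let $x \in A$
  and $y \in C$ be the identity cosets.  We start with the torus
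  $\R^{2h}/\Gamma$.  For each orbit $\Gamma/H$ in the basis of $A$, $B$ or $C$,
  let $T_H=(H \otimes \R)/H$, and let $P$ be $P(a)$, $P(b)$ or $P(c)$,
  respectively.  Attach $T_H \times P$ along the natural map
  $T_H \times * \to \R^{2h}/\Gamma$.  This gives a finite complex $Y_0$ with
  fundamental group $\Gamma$.

  The universal cover of $Y_0$ consists of $\R^{2h}$ together with one
  \emph{piece} $(H \otimes \R) \times P$ for each basis vector, attached along an
  affine subspace.  Collapsing $\R^{2h}$ and projecting each piece to $P$ is a
  homotopy equivalence onto a wedge $W$ as in \S\ref{S:moore}.  It is
  equivariant when $\Gamma$ acts on $W$ by permuting the summands.

  Now consider the following finitely many elements of $\pi_*(Y_0)$:
  \begin{enumerate}[(a)]
  \item $[x,y]$;
  \item $[x,r]$ for $r \in \Rel_1$, and $[r,y]$ for $r \in \Rel_2$;
  \item for each symbol $\sigma$, the elements $(\gamma-1)[x,q_\sigma]$ for
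    $\gamma$ in a basis of $\Lambda_2$, and $(\gamma-1)[q_\sigma,y]$ for $\gamma$
    in a basis of $\Lambda_1$.
  \end{enumerate}
  Each is killed by $p$, so it extends to a map from $P(a+c)$, $P(a+b)$ or
  $P(b+c)$.  We obtain $Y$ by attaching a cone along each of these maps.  The
  universal cover $\tilde Y$ contains a $\Gamma$-orbit of cones for each, so
  Lemma \ref{lem:triple} computes $\pi_n(Y)$.

  The group $\Gamma$ acts simply transitively on the basis of $A \otimes C$.
  Hence the translates of (a) kill exactly the second summand of $\pi_n(W)$.
  What remains is $A \otimes B \otimes C$, and there the Jacobi identity gives
  $[x',[q,y']]=\pm[[x',q],y']$ for all $x' \in A$, $q \in B$ and $y' \in C$.
  Simple transitivity also gives an isomorphism
  $$\F[\Gamma] \otimes B \to A \otimes B \otimes C, \qquad
  \gamma \otimes q \mapsto \gamma(x \otimes q \otimes y).$$
  The basis of $C$ consists of the $\lambda y$ with $\lambda \in \Lambda_1$, and
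  for such $\lambda$ we have
  \begin{equation} \label{slide}
    x \otimes q \otimes \lambda y=\lambda(x \otimes \lambda^{-1}q \otimes y).
  \end{equation}
  Thus the translates of the $[x,r]$ kill exactly
  $\F[\Gamma] \otimes \operatorname{span}(\Lambda_1\Rel_1)$.  Symmetrically,
  those of the $[r,y]$ kill
  $\F[\Gamma] \otimes \operatorname{span}(\Lambda_2\Rel_2)$.  By \eqref{two}, the
  quotient is $\F[\Gamma] \otimes V$.

  Since $\Lambda_2$ acts trivially on $C$, the first family in (c) kills the
  translates of the elements $(\gamma-1)(x \otimes q_\sigma \otimes \lambda y)$.
  The points $\lambda^{-1}q_\sigma$ run over all generators of $V$, so by
  \eqref{slide} this amounts to taking $\Lambda_2$-coinvariants.  The second
  family does the same for $\Lambda_1$.  Hence $\pi_n(Y) \cong V$, and (i) holds.

  Every element of $V_L$ has the form
  $$\Bigl[\Bigl[x,\sum_\sigma\sum_{|v| \leq L} c_{\sigma,v}\,(v,0) \cdot q_\sigma
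      \Bigr],y\Bigr], \qquad 0 \leq c_{\sigma,v}<p.$$
  Since $q_\sigma \in \pi_{b+1}(Y)$ and $b+1 \geq h$, Lemma \ref{lem:sum} gives
  (ii).

  For (iii), note that an $L$-Lipschitz map has a lift whose image lies in
  $\bigcup_{|\gamma|=O(L)}\gamma K$, for a fixed compact $K \subset \tilde Y$.
  This $K$ lies in a subspace $Z_0$ made of $\R^{2h}$, finitely many pieces, and
  finitely many cones attached to their union.  Lemma \ref{lem:triple} also
  applies to $\bigcup_{|\gamma|=O(L)}\gamma Z_0$.  So the class of the map is a
  combination of products $[[x',q],y']$ of basis vectors, each a translate by
  some $|\gamma|=O(L)$ of one of finitely many fixed vectors.  Translating by an
  element of norm $O(L)$ changes such a product into $[[x,q'],y]$, where
  $q' \in S$ has norm $O(L)$.  By (i), the product lies in $V_{O(L)}$.
\end{proof}

\subsection{Prescribing the growth}

We begin with a case in which the whole presentation fits on one line.
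\begin{ex} \label{ex:cantor}
  There is a finite complex $Y$ with $\pi_1(Y)=\Z^4$ such that the growth of
  $\pi_{84}(Y)$ is $\exp\bigl(\Theta(L^{\log 2/\log 3})\bigr)$.
\end{ex}
\begin{proof}
  Take one symbol, two variables, and the rules
  $$e(m,3w)=e(m,3w+2)=e(m,w), \qquad e(m,3w+1)=e(m,-1)=0, \qquad e(m,m)=e(m,0).$$
  Let $I$ be the set of nonnegative integers with no ternary digit $1$, and let
  $\chi$ be its indicator function.  By removing the digits of $w$ one at a time,
  we see that the first two groups of rules are equivalent to
  $e(m,w)=\chi(w)e(m,0)$.  The last rule then says exactly that $e(m,0)=0$ for
  $m \notin I$.  Thus $\dim V_L=\#(I \cap [0,L])$, and we apply Theorem
  \ref{thm:real} with $D=21$.
\end{proof}

In this example the second variable runs a test, while the first remembers the
input and so prevents a large element from acquiring a small representative.  We
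now let the test be an arbitrary program.  Call $I \subset \Z^k$
\emph{effectively closed} if its complement is the union of a recursively
enumerable family of cosets $m+2^t\Z^k$.
\begin{lem} \label{lem:machine}
  If $I \subset \Z^k$ is effectively closed, then there is an affine presentation
  in $2k+3$ variables such that $\dim V_L=\#\{m \in I:|m| \leq L\}$ for all $L$.
\end{lem}
\begin{proof}
  Consider deterministic Turing machines with $k$ one-way input tapes, holding
  the $2$-adic expansions of the coordinates of $m \in \Z^k$, and one binary work
  tape, initially filled with zeros.  There is such a machine which halts exactly
  when $m \notin I$: it enumerates the cosets and compares them with longer and
  longer prefixes of the input.

  A configuration consists of a state $\sigma$ and a vector $w \in \Z^{k+2}$.  The
  coordinates of $w$ record the unread parts of the inputs and the two halves of
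  the work tape, with the lowest digits nearest the heads.  The initial
  configuration is $(\start,(m,0,0))$.  A step reads, removes and appends lowest
  digits.  So for $\sigma \neq \halt$ and $\epsi \in \{0,1\}^{k+2}$, it takes
  $(\sigma,2z+\epsi)$ to $(\sigma',\psi(z))$, where $\sigma'$ and the integer
  affine map $\psi$ depend only on $\sigma$ and $\epsi$.  We use this formula for
  all $z \in \Z^{k+2}$.

  Our symbols are the states and one more symbol $*$.  The variables are
  $(m,w,\tau) \in \Z^k \times \Z^{k+2} \times \Z$, where $\tau$ is the clock.
  Writing $\bar m=e_*(m,0,0)$, we impose the rules
  \begin{align*}
    e_*(m,w,\tau) &= \bar m, & e_{\halt}(m,w,\tau) &= 0, \\
    e_\sigma(m,2z+\epsi,3\tau+1) &= e_{\sigma'}(m,\psi(z),\tau), &
    e_\sigma(m,w,3\tau)=e_\sigma(m,w,3\tau+2) &= \bar m
  \end{align*}
  for all states $\sigma \neq \halt$, and finally
  \begin{equation} \label{init}
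    e_{\start}(m,(m,0,0),\tau)=\bar m.
  \end{equation}

  Ignore \eqref{init} for the moment.  The other rules say: run the machine for
  as long as the clock is $1$ mod $3$; the answer is $0$ if it halts, and
  $\bar m$ if the clock runs out first.  Each step divides the odd integer
  $2\tau+1$ by $3$.  Thus every value of the clock allows only finitely many
  steps, and suitable values allow arbitrarily many.  Since the process is
  deterministic, these rules present the vector space with basis
  $\{\bar m:m \in \Z^k\}$, and every generator $e_\sigma(m,w,\tau)$ equals either
  $0$ or $\bar m$.

  Now impose \eqref{init}.  If $m \in I$, it reads $\bar m=\bar m$ for all
  $\tau$.  If $m \notin I$, it reads $0=\bar m$ for some $\tau$.  So the $\bar m$
  with $m \in I$ form a basis of $V$, and those with $|m| \leq L$ form a basis of
  $V_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
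  The condition is necessary by the trivial bound.  Conversely, suppose that
  $\log g(L)=O(L^\kappa)$, with $\kappa$ a positive integer.  Set $k=2\kappa+1$,
  $h=2k+3$ and $D=\max(21,h)$, and fix $n$ and $p$ accordingly.  The function
  $\rho(\ell)=\lfloor \log_p g(4^\ell) \rfloor$ is computable and nondecreasing,
  and there is an $\ell_0 \geq 0$ such that $\rho(\ell) \leq 2^{k\ell}$ for
  $\ell>\ell_0$.

  The set
  $$J_\ell=2^\ell \cdot \{2^\ell,2^\ell+1,\ldots,2^{\ell+1}-1\}^k$$
  has $2^{k\ell}$ elements, all of norm in $[4^\ell,2 \cdot 4^\ell)$.  For
  $\ell>\ell_0$, let $I_\ell$ consist of its first $\rho(\ell)-\rho(\ell-1)$
  elements in lexicographic order.  Put $I=\{0\} \cup \bigcup_\ell I_\ell$.

  For $\ell \geq t$ we have $I_\ell \subset 2^t\Z^k$.  So the only possible
  $2$-adic accumulation point of $I$ is $0$, and $I$ is closed.  For the same
  reason, whether a coset of $2^t\Z^k$ meets $I$ can be decided by inspecting $0$
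  and the $I_\ell$ with $\ell<t$.  Hence $I$ is effectively closed.

  For $\ell>\ell_0$, exactly $\rho(\ell)-\rho(\ell_0)+1$ points of $I$ have norm
  less than $4^{\ell+1}$.  So Lemma \ref{lem:machine} gives a presentation for
  which $p^{\dim V_L}$ is equivalent to $g$.  Theorem \ref{thm:real} and
  \S\ref{S:thick} complete the proof, with $d=2h$.
\end{proof}

\section{Small fundamental groups}

If we only want undecidability, one variable is enough.  Minsky \cite{Minsky}
showed that there is a program with two nonnegative counters for which it is
undecidable whether it halts on input $(m,0)$.  Each instruction either
increments a counter, or branches on whether a counter is positive and decrements
it if so.

Encode the counters $(i,j)$ as $2^i3^j$.  The two kinds of instruction for the
first counter become the rules
$$e_\sigma(v)=e_{\sigma'}(2v) \qquad\text{and}\qquad
e_\sigma(2v)=e_{\sigma'}(v),\quad e_\sigma(2v+1)=e_{\sigma''}(2v+1).$$
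The second counter is treated in the same way using residues mod $3$, and we add
the rule $e_{\halt}(v)=0$.  Every generator with $\sigma \neq \halt$ has a unique
successor.  So there is a linear functional $\chi$ on $V$ which is $0$ on the
generators whose successors eventually reach $\halt$, and $1$ on the others.
Thus over either $\F$ or $\Z$,
\begin{equation} \label{halting}
  e_{\start}(2^m)=0 \text{ if the program halts on }m, \qquad
  \chi(e_{\start}(2^m))=1 \text{ otherwise.}
\end{equation}

Apply Theorem \ref{thm:real} with $h=1$.  Each generator of $V$ is an explicit
Whitehead product, for which we can compute a PL representative.  This proves
Theorem \ref{B}(i).

With fundamental group $\Z$ there are no transverse lines.  Instead we use
fivefold products, taken modulo a natural subgroup.  Let $S$, $\Rel_1$ and
$\Rel_2$ be as in \eqref{two} for the presentation above, with integer
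coefficients.  Write $s$ and $t$ for the generators of $\Lambda_1$ and
$\Lambda_2$.  Then $S$ is a finite union of copies of $\Z$, on each of which $s$
adds $1$ and $t$ adds some integer $E$.  Let $Q \subset S$ consist of the points
of $[-N,N]$ in every copy, where $N$ exceeds all the coefficients in the rules.
In particular, $\Rel_1$ and $\Rel_2$ lie in the span of $Q$.

Let $Y_0$ be the wedge of $S^1 \times \bigvee_{q \in Q} S^3$ with four more copies
of $S^3$.  Its universal cover is homotopy equivalent to a wedge of $3$-spheres.
Their classes are the $q \in Q$, which are fixed by $\pi_1(Y_0)=\Z$, and four
free orbits $w_i$, $x_i$, $y_i$, $z_i$, indexed by $i \in \Z$.  Each of the
following families of relations consists of finitely many $\pi_1$-orbits:
\begin{align}
  [q,w_i] &= 0, & [q,z_i] &= 0; \label{r1} \\
  [q,x_{i+1}] &= [sq,x_i] \quad (q,sq \in Q), &
  [q,y_{i+1}] &= [tq,y_i] \quad (q,tq \in Q); \label{r2} \\
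  [w_i,[r,x_i]] &= 0 \quad (r \in \Rel_2), &
  [[r,y_i],z_i] &= 0 \quad (r \in \Rel_1). \label{r3}
\end{align}
We impose them by attaching finitely many $6$- and $8$-cells, and call the result
$Y$.  All the classes we use have odd dimension, so Whitehead products are
antisymmetric and satisfy the ungraded Jacobi identity.  Define
$$J=\sum_{q \in Q}[q,\pi_9(Y)] \subset \pi_{11}(Y), \qquad
\langle q,i,j \rangle=\bigl[[w_0,[q,x_i]],[y_j,z_0]\bigr], \qquad
\beta_m=\langle q_{\start},2^m,0 \rangle.$$
\begin{lem} \label{lem:J}
  The class $\beta_m$ lies in $J$ if and only if the program halts on $m$.
\end{lem}
\begin{proof}
  Expanding $[q,[[w_0,x_i],[y_j,z_0]]]$ by the Jacobi identity and using
  \eqref{r1}, we find that
  \begin{equation} \label{pass}
    \langle q,i,j \rangle \equiv -\bigl[[w_0,x_i],[[q,y_j],z_0]\bigr] \pmod J.
  \end{equation}
  Within each copy of $\Z$ in $S$, the first relation in \eqref{r2} gives
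  $\langle q,i,j \rangle=\langle 0,q+i,j \rangle$.  The second, together with
  \eqref{pass}, gives $\langle 0,i,j+1 \rangle \equiv \langle E,i,j \rangle$.  So
  modulo $J$, the class $\langle q,i,j \rangle$ depends only on the point
  $s^it^jq \in S$.  By \eqref{r3} and \eqref{pass}, the resulting homomorphism
  $B \to \pi_{11}(Y)/J$ kills $t^j\Rel_2$ and $s^i\Rel_1$ for all $i$ and $j$.  It
  therefore factors through $V$, and it sends $e_{\start}(2^m)$ to $\beta_m$.  By
  \eqref{halting}, $\beta_m \in J$ if the program halts.

  For the converse, let $\mathfrak g$ be the graded Lie algebra over $\mathbb Q$
  with generators $q,w_i,x_i,y_i,z_i$ in degree $2$ and relations
  \eqref{r1}--\eqref{r3}.  By Quillen's theorem \cite{Quillen}, every positively
  graded Lie algebra over $\mathbb Q$ is the homotopy Lie algebra of a simply
  connected rational space.  Let $K$ be such a space for $\mathfrak g$.  The
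  obvious map $\tilde Y_0 \to K$ extends over $\tilde Y$.  This gives a
  bracket-preserving map from the odd-dimensional homotopy of $\tilde Y$ to
  $\mathfrak g$.

  Define a linear functional $\Phi$ on the free associative algebra on the same
  generators by
  $$\Phi(w_0\,x_i\,q\,y_j\,z_0)=\chi(s^it^jq),$$
  and by $\Phi=0$ on all other monomials.  We claim that $\Phi$ vanishes on the
  two-sided ideal generated by the relations.  For \eqref{r1}, this is because
  $q$ is never adjacent to $w_i$ or $z_i$ in the displayed monomials.  In
  \eqref{r2}, only the terms $x_{i+1}q-x_i(sq)$ and $qy_{i+1}-(tq)y_i$ can
  contribute, and their contributions cancel.  In \eqref{r3}, only the terms
  $w_0x_0r$ and $ry_0z_0$ can contribute.  They give $\chi(t^jr)$ for
  $r \in \Rel_2$ and $\chi(s^ir)$ for $r \in \Rel_1$, and both are zero.

  So $\Phi$ defines a functional on $\mathfrak g$, and hence on $\pi_{11}(Y)$.  It
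  vanishes on $J$, since every monomial of a commutator with $q$ begins or ends
  with $q$.  Finally, $\Phi(\langle q,i,j \rangle)=-\chi(s^it^jq)$.  If the
  program does not halt, then $\Phi(\beta_m)=-1$ and $\beta_m \notin J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
  Part (i) was proved above.  For (ii), let $X$ be the connected sum of copies of
  $S^3 \times S^8$ indexed by $Q$.  Let $f:X \to \bigvee_Q S^3 \subset Y$ pinch
  the connected sum to a wedge and project each summand to its $3$-sphere.  Let
  $f_m$ be obtained from $f$ by adding $\beta_m$ on the top cell.

  The top cell is attached along $\sum_q[\iota_q,\iota_q']$, where $\iota_q$ and
  $\iota_q'$ are the $3$- and $8$-spheres.  By the theorem of Barcus and Barratt
  \cite{BB}, adding a class on this cell preserves the based homotopy class of
  $f$ if and only if the class lies in
  $$\sum_q\bigl([f_*\iota_q,\pi_9(Y)]+[\pi_4(Y),f_*\iota_q']\bigr)=J.$$
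  Rotating the factor $S^1$ gives a self-homotopy of $f$ which drags the
  basepoint around a generator of $\pi_1(Y)$.  So a based map which is freely
  homotopic to $f$ is also based homotopic to it.  By Lemma \ref{lem:J},
  $f_m \simeq f$ if and only if the program halts on $m$.

  In both (i) and (ii), a computable bound on the Lipschitz constants of
  homotopies would let us decide the problem.  We would search the finitely many
  simplicial maps on a sufficiently fine subdivision of the cylinder for one
  whose ends are simplicial approximations of the given maps.  Hence there is no
  such bound.

  For (iii), let $Y'=Y \vee \bigvee_{q \in Q}S^9$, with new spheres $\theta_q$, and
  let $\omega=\sum_q[q,\theta_q]$.  Set
  $$Z=Y' \cup_\omega e^{12}, \qquad Z_m=Y' \cup_{\omega+\beta_m} e^{12}.$$
  We claim that $Z_m \simeq Z$ if and only if $\beta_m \in J$.  Suppose that
  $\beta_m=\sum_q[q,\xi_q]$ with $\xi_q \in \pi_9(Y)$.  The self-equivalence of
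  $Y'$ which fixes $Y$ and sends $\theta_q$ to $\theta_q+\xi_q$ takes $\omega$ to
  $\omega+\beta_m$, so $Z_m \simeq Z$.

  Conversely, let $F:Z \to Z_m$ be a based cellular homotopy equivalence.  There
  are no cells of dimension $10$ or $11$, so $F$ restricts to a self-equivalence
  of $Y'$.  This carries the kernel of $\pi_{11}(Y') \to \pi_{11}(Z)$ onto the
  kernel of $\pi_{11}(Y') \to \pi_{11}(Z_m)$.  Hence $\omega+\beta_m$ lies in the
  $\pi_1$-submodule generated by $\sum_q[F_*q,F_*\theta_q]$.  Each $F_*q$ is a
  $\pi_1$-invariant element of $\pi_3(Y')=\Z^Q \oplus \Z[\Z]^4$, and therefore
  lies in $\Z^Q$.  It follows that $\omega+\beta_m \in \sum_q[q,\pi_9(Y')]$.
  Collapsing the $9$-spheres, we get $\beta_m \in J$, as claimed.

  Given $m$, we can compute a $12$-dimensional simplicial complex homotopy
  equivalent to $Z_m$, an embedding of it in $\R^{30}$, and a triangulation of
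  $M_m=M(Z_m)$.  This is a closed $29$-manifold with fundamental group $\Z$.  Put
  $M=M(Z)$.  If the program halts on $m$, then $M_m$ is PL homeomorphic to $M$ by
  \S\ref{S:thick}.  Conversely, if $M_m \simeq M$, then the composite
  $Z \to M \to M_m \to Z_m$ is an isomorphism on $\pi_i$ for $i \leq 16$.  As
  both complexes are $12$-dimensional, it is a homotopy equivalence, and so the
  program halts.
\end{proof}

\section{Nilpotent spaces}

In all the examples so far, the first nontrivial higher homotopy group is
infinitely generated as an abelian group.  In this section we show that
polynomial growth for all domains rules this out, and in fact characterizes
virtual nilpotence.  The three implications of Theorem \ref{C} are proved in
turn.

\begin{proof}[Proof of (i)$\Rightarrow$(ii)]
  Take $X=Y \vee S^n$, and suppose that $\mathrm{id} \vee f$ and
  $\mathrm{id} \vee f'$ are freely homotopic.  The loop traced by the basepoint
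  comes from a self-homotopy of $\mathrm{id}_Y$, so it acts trivially on
  $\pi_n(Y)$.  Hence $f$ and $f'$ are based homotopic.  Thus $\pi_n(Y)$ injects
  into $[X,Y]$ with at most a linear increase in Lipschitz constants.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)]
  By Gromov's theorem \cite{GrPG}, $\Gamma=\pi_1(Y)$ is virtually nilpotent.  Let
  $\gamma \in \Gamma$ and $\alpha \in \pi_n(Y)$, with $n \geq 2$.  By Lemma
  \ref{lem:sum}, the $2^L$ sums $\sum_{0 \leq i<L}c_i\gamma^i\alpha$ with
  $c_i \in \{0,1\}$ have $O(L)$-Lipschitz representatives.  For large $L$, two of
  them must coincide.  So $\alpha$ is killed by a nonzero polynomial in $\gamma$
  with coefficients in $\{0,\pm1\}$.  This has two consequences.

  First, $\Z[\gamma^{\pm1}]\alpha$ is a finitely generated abelian group.  Since a
  finite index subgroup of $\Gamma$ is a product of finitely many cyclic
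  subgroups, $\Z[\Gamma]\alpha$ is finitely generated as well.  We deduce by
  induction that each $\pi_n(Y)$ is a finitely generated abelian group.  Indeed,
  if this holds below degree $n$, then by Serre's form of the Hurewicz theorem
  the map $\pi_n(Y) \to H_n(\tilde Y)$ has finitely generated kernel.  Its image
  is a finitely generated module, since $\Z[\Gamma]$ is Noetherian \cite{Hall}.
  So $\pi_n(Y)$ is a finite sum of groups $\Z[\Gamma]\alpha$.

  Second, every eigenvalue $\mu$ of $\gamma$ on $\pi_n(Y) \otimes \mathbb C$ is a
  root of a nonzero polynomial with coefficients in $\{0,\pm1\}$.  To see this,
  apply an eigenvector of the dual action to an $\alpha$ on which it does not
  vanish.  Thus $|\mu|<2$, and applying this to powers of $\gamma$ gives
  $|\mu| \leq 1$.

  Now restrict to the finite index subgroup of $\Gamma$ which acts trivially on
  the torsion of $\pi_n(Y)$ and on $\pi_n(Y) \otimes \Z/3$.  For its elements,
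  $(\mu-1)/3$ is an algebraic integer whose conjugates all have modulus at most
  $2/3$, so $\mu=1$.  By Kolchin's theorem, this subgroup acts nilpotently on
  $\pi_n(Y)$.

  Hence some finite cover $Y'$ has a nilpotent Postnikov section in degree
  $\dim Y$.  A space is nilpotent if and only if its fundamental group is
  nilpotent and acts nilpotently on each homology group of its universal cover
  \cite[II.2.18--2.19]{HMR}.  Apply this first to the Postnikov section and then
  to $Y'$, whose universal cover has no homology above degree $\dim Y$.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i)]
  We describe the class of each $L$-Lipschitz map by a bounded number of integers
  of polynomial size.  Let $Y' \to Y$ be a regular cover with finite deck group
  $G$ and $Y'$ nilpotent.  All cochains below are normalized.

  \emph{The tower.}  Refine the Postnikov tower of $Y \to BG$ using the lower
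  central series of $\pi_1(Y')$ and of its actions on the higher homotopy groups.
  On $G$-covers, this gives a tower of free $G$-simplicial sets
  $P_r \to \cdots \to P_0=EG$, together with a $(\dim X+1)$-connected simplicial
  map $Y \to P_r/G$.  Here $Y$ is ordered by passing to its barycentric
  subdivision.  An $m$-simplex of $P_j$ is a pair
  $$(\sigma,u), \qquad \sigma:\Delta^m \to P_{j-1}, \qquad
  u \in C^{n_j}(\Delta^m;A_j), \qquad \delta u=\sigma^*k_j.$$
  The $G$-module $A_j$ is either finite or free abelian of finite rank, and
  $k_j$ is any equivariant cocycle in a prescribed equivariant cohomology class.

  Fix invariant norms on the $A_j \otimes \R$.  The \emph{size} of a simplex of
  $P_j$ is the largest norm of a value of one of its $j$ cochains.  In each
  dimension, the number of simplices of size at most $R$ is polynomially bounded
  in $R$.  Call a cochain on $P_j$ \emph{tame} if its value on a simplex is
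  polynomially bounded in the size.  Call a real polynomial differential form on
  $P_j$ \emph{tame} if, for each $m$, its restrictions to $m$-simplices have
  bounded polynomial degree and coefficients polynomially bounded in the size.

  Tame forms constitute a differential graded algebra.  We use the integration
  map $\int$ from forms to cochains, the Whitney chain map $\mathcal W$ in the
  other direction, and Dupont's homotopy $\mathcal H$, which satisfies
  $\mathrm{id}-\mathcal W\!\int=d\mathcal H+\mathcal Hd$ \cite{Dupont}.  These are
  natural operators, linear on each standard simplex.  So they are equivariant
  and preserve tameness.

  \emph{The $k_j$ can be chosen tame.}  We prove this by induction, along with
  the following statement: there is a $G$-equivariant quasi-isomorphism from a
  commutative differential graded algebra $\mathcal M_j$ to the polynomial forms
  on $P_j$ whose image consists of tame forms.  Start with $\mathcal M_0=\R$.  If
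  $A_j$ is finite, then $k_j$ is automatically tame and we take
  $\mathcal M_j=\mathcal M_{j-1}$.

  Otherwise, by averaging over $G$, the real class of $k_j$ has an invariant
  representative $z \in \mathcal M_{j-1} \otimes A_j$, and
  $k_j=\int z+\delta\eta$ for an equivariant real cochain $\eta$.  Since $G$ acts
  freely, we can write $\eta=\eta'+e$, with both terms equivariant, $\eta'$
  integral and $e$ bounded.  Replace $k_j$ by the tame cocycle
  $k_j-\delta\eta'=\int z+\delta e$.

  The tautological cochain $u$ on $P_j$ then satisfies $\int z=\delta(u-e)$.
  Therefore $z$ has the tame equivariant primitive
  $\mathcal W(u-e)+\mathcal Hz$, which restricts to the fundamental class of the
  fiber $K(A_j,n_j)$.  Let $\mathcal M_j$ be obtained from $\mathcal M_{j-1}$ by
  freely adjoining the components of this primitive.  By the Hirsch lemma for
  principal fibrations \cite{GM}, it maps to the forms on $P_j$ by a
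  quasi-isomorphism.  This completes the induction.

  \emph{Removing the subdivision.}  Order the vertices of $X$, and let $X_i$ be
  its $i$th barycentric subdivision.  An $L$-Lipschitz map $f:X \to Y$ is
  homotopic to an order-preserving simplicial map on some $X_i$ with
  $i=O(\log L)$.  The composite $X_i \to P_r/G$ uses only simplices of bounded
  size, since $Y$ is finite.  Let $T$ be the mapping telescope of the last vertex
  maps $X_i \to X_{i-1} \to \cdots \to X$.  We extend our map from $X_i$ to $T$,
  one stage of the tower at a time.

  The map to the Kan complex $P_0/G$ extends because $X_i \subset T$ is a weak
  equivalence.  This determines a $G$-cover of $T$.  Given the extension $F$ at
  stage $j-1$, we must extend a bounded equivariant primitive of $F^*k_j$ from
  the cover of $X_i$ to that of $T$.

  By acyclic models, the integral chain complex of the cylinder of
  $X_{l+1} \to X_l$, relative to $X_{l+1}$, has a contraction given by the same
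  formula over every simplex of $X_l$.  This contraction lifts to covers, and its
  $\ell^1$ operator norm is bounded in terms of $\dim X$.  So a primitive extends
  across one cylinder with supremum norm at most $C_0$ times the sum of its
  previous norm and the norm of $F^*k_j$.  Crossing all $i$ cylinders costs a
  factor of at most $(2C_0)^i=L^{O(1)}$.  If $F$ uses simplices of size
  $L^{O(1)}$, then $F^*k_j$ has norm $L^{O(1)}$ by tameness.  Hence the extension
  at stage $j$ also uses simplices of size $L^{O(1)}$.

  After $r$ stages, restrict to the end $X$ of the telescope.  We get a
  simplicial map $X \to P_r/G$ in the class of $f$, defined on the original
  triangulation, whose simplices have size $L^{O(1)}$.  There are polynomially
  many such maps.  Since $[X,Y] \to [X,P_r/G]$ is injective, the growth of
  $[X,Y]$ is polynomially bounded.
\end{proof}

\end{document}
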